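# The coideals of q-deformed compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact connected Lie group and $0<q<1$. We classify all coideal $*$-subalgebras of $\mathcal O(G_q)$, that is, all embeddable quantum homogeneous spaces of $G_q$. Each is the algebra of invariants of a quantum symmetric pair in a standard Levi subalgebra, extended by a subgroup of the torus. We also classify the coideal $*$-subalgebras of the quantized enveloping algebra whose Cartan part is closed. As a corollary, every idempotent state on $G_q$ is the Haar state of a quantum subgroup.

## 1. Introduction

### 1.1 Previous results

The coideal $C^*$-subalgebras of $C(G)$ correspond to the closed subgroups of $G$. The deformation $G_q$ has coideals that do not come from quantum subgroups, such as the Podleś spheres [P]. The following was known.

- Tomatsu [T] classified the coideals of $C(SU_q(2))$. De Commer and Yamashita [DY] classified all ergodic actions of $SU_q(2)$.
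- Franz, Skalski and Tomatsu [FST] proved that all idempotent states on $U_q(2)$, $SU_q(2)$ and $SO_q(3)$ come from quantum subgroups.
- In higher rank, Letzter [L1, L2] constructed the quantum symmetric pairs. She characterized them as the maximal coideal subalgebras specializing to a given $U(\mathfrak g^\theta)$. Their $*$-invariant forms are treated in [DNTY].
- Heckenberger, Schneider and Kolb [HS, HK1, HK2] classified the coideal subalgebras of $U_q(\mathfrak g)$ that contain the Cartan part, and those in a Borel part whose group-likes form a group. The general problem is recorded as open in [HK1, LV2].
- Karolinsky [Ka] solved the semiclassical problem by classifying the Poisson homogeneous spaces of $G$.

To my knowledge, neither the coideals nor the idempotent states had been classified for any simple $G$ of rank at least two. We do both for every $G$ and every fixed $q\in(0,1)$, without assuming that a coideal has a classical limit.

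### 1.2 Notation

Let $P$ be the character lattice of a maximal torus of $G$, with a Weyl-invariant inner product and simple roots $\alpha_i$, $i\in I$. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $H=\operatorname{Hom}(P,\mathbb C^\times)$. Define $K_\mu\in H$ by $K_\mu(\lambda)=q^{(\mu,\lambda)}$, and put $K_i=K_{\alpha_i}$.

Let $U$ be $U_q(\mathfrak g)$, in the conventions of [J], with its Cartan part enlarged to the group algebra $\mathbb C[H]$. It is a Hopf $*$-algebra with
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i,\qquad h^*=\bar h .$$

A *module* is a finite-dimensional $U$-module with weights in $P$. Modules are unitarizable, and their matrix coefficients $a_{f,v}(x)=f(xv)$ span the Hopf $*$-algebra $\mathcal O=\mathcal O(G_q)$.

Subalgebras are unital. For a subalgebra $B\subset U$ put
$$V^B=\{v\in V: bv=\varepsilon(b)v\text{ for all }b\in B\},$$
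and let $\mathcal O^B$ be the span of the $a_{f,v}$ with $v\in V^B$.

We classify the left coideal $*$-subalgebras $A\subset\mathcal O$, meaning $\Delta A\subset\mathcal O\otimes A$. By Peter–Weyl theory, completion identifies them with the left coideals of $C(G_q)$ and of $L^\infty(G_q)$.

For a subgroup $\Xi\subset P$ put $\Gamma_\Xi=\{h\in H:h|_\Xi=1\}$. These are the Zariski closed subgroups of $H$. The annihilator of $\Gamma_\Xi$ in $P$ is $\Xi$, and $K_\mu\in\Gamma_\Xi$ if and only if $\mu\perp\Xi$.

For $X\subset I$, let $U_X$ be generated by $E_j,F_j,K_j^{\pm1}$ for $j\in X$. Let $w_X$ be the longest element of the corresponding Weyl group. Write $\operatorname{ad}(u)y=u_{(1)}yS(u_{(2)})$.

For $k\notin X$, the $U_X$-module $M_k^+=\operatorname{ad}(U_X)E_k$ is simple and finite-dimensional, with lowest weight vector $E_k$. Along a reduced word for $w_X$, apply to $E_k$ successively the largest divided powers of the $\operatorname{ad}E_j$ that do not give zero. The result is a highest weight vector $Z_k$ of weight $w_X\alpha_k$. Put $n_k=\operatorname{ht}(w_X\alpha_k-\alpha_k)$.

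### 1.3 Results

A **datum** $\mathbf d=(J,X,\tau,\Xi,c,s)$ consists of the following. The index $k$ runs over $J\setminus X$, and $J_0=\{k:\tau k=k,\ n_k=0\}$.

- **(D1)** Subsets $X\subset J\subset I$ and an involution $\tau$ of $J$ preserving the numbers $(\alpha_i,\alpha_j)$. We require $\alpha_{\tau j}=-w_X\alpha_j$ for $j\in X$, and that $n_k$ is even if $\tau k=k$. Thus $(X,\tau)$ is a Satake diagram on $J$.
- **(D2)** A subgroup $\Xi\subset P$ that contains every $\alpha_k+w_X\alpha_{\tau k}$. It is orthogonal to every $\alpha_k-\alpha_{\tau k}$ and to $\alpha_j$ for $j\in X$.
- **(D3)** Complex numbers $c_k$ with $\bar c_kc_{\tau k}=(-1)^{n_k}q^{-(\alpha_k,\,\alpha_{\tau k}+w_X\alpha_k)}$. We require $c_k=c_{\tau k}$ if $n_k=0$ and $\alpha_k\perp\alpha_{\tau k}$.
- **(D4)** Complex numbers $s_k$ with $\bar s_k=q_k^2\bar c_ks_k$. We require $s_k=0$ unless $k\in J_0$, $\alpha_k\in\Xi$, and $\langle\alpha_k,\alpha_j^\vee\rangle$ is even for all $j\in J_0$.

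The datum is **even** if $\langle\Xi,\alpha_j^\vee\rangle\subset2\mathbb Z$ for all $j\in J_0$. Let $B_{\mathbf d}$ be generated by $U_X$, $\Gamma_\Xi$ and Letzter's elements
$$B_k=F_k+c_kZ_{\tau k}K_k^{-1}+s_kK_k^{-1}\qquad(k\in J\setminus X).\tag{1}$$
We also write $B_j=F_j$ for $j\in X$.

**Theorem A.** *The map $\mathbf d\mapsto\mathcal O^{B_{\mathbf d}}$ is a bijection from the even data onto the left coideal $*$-subalgebras of $\mathcal O(G_q)$.*

**Theorem B.** *The map $\mathbf d\mapsto B_{\mathbf d}$ is a bijection from the data onto the right coideal $*$-subalgebras $B\subset U$ for which $B\cap H$ is a Zariski closed subgroup.*

**Corollary C.** *Every idempotent state on $C(G_q)$ is the Haar state of a closed quantum subgroup. These states are in bijection with the pairs $(X,\Xi)$, where $X\subset I$ and $\Xi\subset P$ is a subgroup orthogonal to $\alpha_j$ for all $j\in X$.*

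Theorem B also describes any right coideal $*$-subalgebra $C$ of the ordinary $U_q(\mathfrak g)$ whose group-likes form a group $\Gamma_0$. Let $\Gamma$ be the Zariski closure of $\Gamma_0$. The coideals $C\gamma$, for $\gamma\in\Gamma/\Gamma_0$, have independent socles. Hence the group-likes of $C\cdot\mathbb C[\Gamma]$ form exactly $\Gamma$, and $C\cdot\mathbb C[\Gamma]$ is some $B_{\mathbf d}$. We do not treat coideal subalgebras that are not $*$-invariant.

For $SU(2)$, Theorem A recovers Tomatsu's list. The data with $J=X$ give the quotients by quantum subgroups. For $J=I$ and $X=\emptyset$, the lattice $\mathbb Z\alpha$ gives the nonstandard Podleś spheres, and $2\mathbb Z\alpha$ gives the quantum real projective plane.

### 1.4 Method

Lentner and Vocke [LV1] build their Borel subalgebras on the following observation. The $q$-commutator of the character-shifted root vectors $EK^{-1}+\lambda K^{-1}$ and $F+\lambda'K^{-1}$ produces $K^{-2}$, unless
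$$\lambda\lambda'=\frac{q^2}{(1-q^2)(q-q^{-1})}.$$
This constant is negative, whereas two mutually adjoint shifts have $\lambda\lambda'\ge0$. So a shifted root vector in a $*$-subalgebra always forces a Cartan element into it.

This determines the intersection of a coideal $*$-subalgebra with the Borel parts (Proposition 3.2). Both theorems are derived from that proposition.

## 2. Preliminaries

Write $U^\geq=U^+\mathbb C[H]$, $U^\leq=U^-\mathbb C[H]$, $L_J=U_J\mathbb C[H]$ and $Q_J=\sum_{j\in J}\mathbb N\alpha_j$. Let $V_\lambda$ be the simple module with unit highest weight vector $\xi_\lambda$, and let $\xi_\lambda^*$ be the dual weight functional.

We use the following known facts.

**(F1)** The map $U\to\mathcal O^*$ is injective. The proof of [J, 5.11] applies, by linear independence of characters.

**(F2)** [J, Ch. 7] There are elements $\sum_ry_{\beta,r}\otimes x_{\beta,r}\in U^-_{-\beta}\otimes U^+_\beta$ such that
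$$v\otimes u\mapsto\sum_{\beta,r}x_{\beta,r}u\otimes K_{\mu+\beta}\,y_{\beta,r}v\qquad(u\text{ of weight }\mu)$$
is a module map. The element for $\beta=0$ is $1\otimes1$. The element for $\beta=\alpha_i$ is a nonzero multiple of $F_i\otimes E_i$.

**(F3)** Call a dominant $\lambda$ *of type $J$* if $J=\{i:\lambda\perp\alpha_i\}$. Then $\omega_\lambda=\xi_\lambda\otimes\xi_\lambda^*\in V_\lambda\otimes V_\lambda^*$ is $L_J$-invariant, and $E_k\omega_\lambda$ and $F_k\omega_\lambda$ are nonzero for $k\notin J$. Every $L_J$-invariant vector of a module is the image of such an $\omega_\lambda$ under a module map. This follows from the presentation of $V_\lambda\otimes V_\lambda^*$ in [Lu, §23.3].

**(F4)** (Masuoka [M, Theorem 1.3].) Let $\mathfrak I$ be a left ideal and coideal of a pointed Hopf algebra $\mathcal H$. Put $C=\{x:\Delta x-1\otimes x\in\mathfrak I\otimes\mathcal H\}$ and $C^+=C\cap\ker\varepsilon$. Then $\mathfrak I=\mathcal HC^+$.

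### 2.1 Leading terms

Arguments of this kind go back to [L1, HK1]. Put $N^+=U^+$ and $N^-=(U^+)^*$, and let $N^-_\alpha=(U^+_\alpha)^*$. The decomposition
$$U=\bigoplus_{\alpha,\beta\in Q_I,\ h\in H}N^-_\alpha N^+_\beta h$$
makes $U$ a coalgebra graded by the *degree* $(\alpha,\beta)$. In particular $U$ is pointed, and every nonzero right coideal contains an element of $H$.

For $y\in N^-_\alpha N^+_\beta$, the components of $\Delta(yg)$ with one leg of degree zero are $yg\otimes g$ and $K_{\alpha+\beta}g\otimes yg$. For $y\in N^-N^+$ and $g\in H$ put
$$\delta_g(y)=\Delta(yg)-yg\otimes g .$$

Fix $\Gamma=\Gamma_\Xi$. Let $\theta$ be the orthogonal involution of $P\otimes\mathbb R$ that is $-1$ on $\Xi$ and $+1$ on $\Xi^\perp$.

**Lemma 2.1.** *Let $C'\subsetneq C$ be $\operatorname{Ad}\Gamma$-stable right coideals of $U$.*

*(a) There are $g\in H$ and an $\operatorname{Ad}\Gamma$-eigenvector $y\in N^-N^+$ with $yg\in C\setminus C'$ and $\delta_g(y)\in C'\otimes U$.*

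*(b) Call a degree $(\alpha,\beta)$ marked if $y_{\alpha,\beta}\ne0$ and $K_{\alpha+\beta}g\in\Gamma$. Then $\alpha-\theta\beta$ is the same for all marked degrees.*

*Proof.* (a) The comodule $C/C'$ has a one-dimensional subcomodule. So for some $g$ the space
$$C_g=\{x\in C:\Delta x-x\otimes g\in C'\otimes U\}$$
is larger than $C'$. Taking the coefficient of $g$ in the second leg of $\Delta x$ projects $x$ onto $N^-N^+g$. For $x\in C_g$ this changes $x$ by an element of $C'$. Hence the $\operatorname{Ad}\Gamma$-stable space $C_g\cap N^-N^+g$ is not contained in $C'$. Choose an eigenvector in it outside $C'$.

(b) Let $(a,b)$ be the difference of two marked degrees. Then $a+b\perp\Xi$ and $b-a\in\Xi$. Therefore $\theta b=a$. ∎

### 2.2 The modules $M_k^\pm$

Fix $X\subset I$. A direct calculation gives
$$(\operatorname{ad}(E_j)y)^*=-\operatorname{ad}(F_j)(y^*).\tag{2}$$
Thus $M_k^-=(M_k^+)^*$ is a simple $\operatorname{ad}U_X$-module with highest weight vector $E_k^*$.

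**Lemma 2.2.** *If $m\in M_k^\pm$, then $\delta_1(m)\in U_XK_k\otimes U$. Conversely, let $0\neq m\in N^\pm_\beta$ with $\beta\notin Q_X$ and $\delta_1(m)\in L_X\otimes U$. Then $m\in M^\pm_k$ for some $k\notin X$.*

*Proof.* Applying $*$, it suffices to treat the sign $+$. For $m=\operatorname{ad}(u)E_k$ we have
$$\delta_1(m)=u_{(1)}K_kS(u_{(3)})\otimes\operatorname{ad}(u_{(2)})E_k,$$
which gives the first claim.

For the converse, $\Delta m$ has a nonzero component in $U\otimes E_k$ for some $k$, by [Lu, 1.2.15]. Then $\beta-\alpha_k\in Q_X$, so $k\notin X$ and $m\in U_X^+E_kU_X^+=M_k^+U_X^+$. Write $m=\sum m_au_a$ accordingly.

Let $\pi:U^\geq\to U_X^+\mathbb C[H]$ be the Hopf projection killing the $E_i$ with $i\notin X$. The map $x\mapsto x_{(1)}S(\pi(x_{(2)}))$ fixes $m$ and sends $m_au_a$ to $\varepsilon(u_a)m_a$. Hence $m\in M_k^+$. ∎

For a highest weight vector $y$ of a finite-dimensional $\operatorname{ad}U_X$-module, define $y^\downarrow$ by applying maximal divided powers of the $\operatorname{ad}F_j$ along a reduced word for $w_X$. Neither $y^\downarrow$ nor $Z_k$ depends on the word [Lu, 39.3.7]. Reversing the word gives $Z_k^\downarrow=E_k$, and (2) gives $(E_k^*)^\downarrow=(-1)^{n_k}Z_k^*$.

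Suppose that $\alpha_k+w_X\alpha_l$ is orthogonal to $Q_X$, and that $s=0$ unless $n_k=0$. Then $y=E_k^*+cZ_l+s$ is a highest weight vector, and
$$(y^\downarrow K_k^{-1})^*=\Big(\bar c\,q^{(\alpha_k,\alpha_l)}E_l^*+(-1)^{n_k}q^{-(\alpha_k,w_X\alpha_k)}Z_k+\bar s\Big)K_k^{-1}.\tag{3}$$
Note also that if a subalgebra $B$ contains $U_X$, then $BK_k$ is $\operatorname{ad}U_X$-stable.

Since $B_k=(E_k^*+c_kZ_{\tau k}+s_k)K_k^{-1}$, Lemma 2.2 and (3) give the following.

**Lemma 2.3.** *For every datum, $B_{\mathbf d}$ is a right coideal $*$-subalgebra. So is its subalgebra $B'_{\mathbf d}$ generated by $U_X$, the $K_kK_{\tau k}^{-1}$ and the $B_k$.*

### 2.3 Rank one

The next fact is due to Koornwinder [Ko]. We prove it by iterating a character shift.

**Lemma 2.4.** *Let $b=F_j+cE_jK_j^{-1}+sK_j^{-1}$ with $|c|=q_j^{-2}$ and $\bar s=q_j^2\bar cs$. Then $b-s$ is invertible on every finite-dimensional $U_{\{j\}}$-module whose weights are all odd.*

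*Proof.* Choose $\kappa$ with $\kappa^2=cq_j$. Then $s/\kappa$ is real. The function $[t]=(q_j^t-q_j^{-t})/(q_j-q_j^{-1})$ is a bijection of $\mathbb R$, so $s=\kappa[t_0]$ for a real $t_0$. We have
$$\Delta b=b\otimes K_j^{-1}+1\otimes(b-sK_j^{-1}).\tag{4}$$
Triangularize $b$ on a module $V$. On $V\otimes\mathbb C^2$, an eigenvalue $x=\kappa[t]$ contributes the diagonal block $F_j+cE_jK_j^{-1}+xK_j^{-1}$. This block has trace $[2]x$ and determinant $x^2-\kappa^2$, so its eigenvalues are $\kappa[t\pm1]$.

Starting from the trivial module, the eigenvalues on odd tensor powers of $\mathbb C^2$ are $\kappa[t_0+m]$ with $m$ odd. None equals $s$. ∎

## 3. Coideal $*$-subalgebras of $U$

In this section $B\subset U$ is a right coideal $*$-subalgebra with $B\cap H=\Gamma=\Gamma_\Xi$.

**Lemma 3.1.** *If $f=F_k+tK_k^{-1}\in B$ for some $t\in\mathbb C$, then $U_{\{k\}}\subset B$.*

*Proof.* We have $f^*=K_k^{-1}E_k+\bar tK_k^{-1}$. The Lentner–Vocke commutator is
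$$f^*f-q_k^2ff^*=\frac1{q_k-q_k^{-1}}+\Big(\frac1{q_k^{-1}-q_k}+(1-q_k^2)|t|^2\Big)K_k^{-2}.$$
The coefficient of $K_k^{-2}$ is positive, so $K_k^{-2}\in\Gamma$. Hence $\alpha_k\perp\Xi$ and $K_k^{\pm1}\in B$. It follows that $F_k,E_k\in B$. ∎

Put $X=\{j:F_j\in B\}$. Then $U_X\subset B$ and $Q_X\perp\Xi$.

**Proposition 3.2.** *We have $B\cap U^\geq=U_X^+\mathbb C[\Gamma]$ and $B\cap U^\leq=U_X^-\mathbb C[\Gamma]$.*

*Proof.* The second equality is the adjoint of the first. Suppose the first fails, and apply Lemma 2.1 to $C'=U_X^+\mathbb C[\Gamma]\subsetneq B\cap U^\geq$. We obtain $g$ and $y=\sum y_\beta\in N^+$.

Since $C'$ is graded, each $\delta_g(y_\beta)$ lies in $C'\otimes U$. So every nonzero degree occurring in $y$ is marked, and by Lemma 2.1(b) there is at most one. Thus $y=m+t$, where $t\in\mathbb C$ and $m$ is homogeneous of some degree $\beta\neq0$.

If $m=0$ or $\beta\in Q_X$, then $g\in\Gamma$ and $yg\in C'$, which is excluded. By Lemma 2.2, $m\in M_k^+$ for some $k\notin X$. Then $K_kg\in\Gamma$, so $m+t\in BK_k$.

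If $m\notin\mathbb CE_k$, a nonempty monomial in the $\operatorname{ad}F_j$, $j\in X$, sends $m+t$ to a nonzero multiple of $E_k$. In either case $(E_k+t')K_k^{-1}\in B$ for some $t'$. Taking the adjoint and using Lemma 3.1 gives $k\in X$, a contradiction. ∎

In particular,
$$B\cap N^\pm g=0\qquad\text{for }g\notin\Gamma.\tag{5}$$

Call $J\supset X$ *good* if $J\setminus X$ has an involution $\tau$ such that, for each $k\in J\setminus X$:

- $\alpha_k-\alpha_{\tau k}\perp\Xi$ and $\alpha_k+w_X\alpha_{\tau k}\in\Xi$;
- $B$ contains an element $B_k$ of the form (1) with $c_k\ne0$.

For such $k$ we have $\theta\alpha_k=-w_X\alpha_{\tau k}$. Hence $\theta$ preserves the real span $\mathbb RQ_J$. Also $K_k\notin\Gamma$, so $B_k$ is unique by (5). The set $X$ is good.

**Proposition 3.3.** *If $J$ is a maximal good set, then $B\subset L_J$.*

*Proof.* Otherwise apply Lemma 2.1 to $C'=B\cap L_J\subsetneq B$, obtaining $y$ and $g$.

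*Step 1: the shape of $y$.* Each homogeneous component satisfies $\delta_g(y_{\alpha,\beta})\in L_J\otimes U$. If $y_{\alpha,\beta}\neq0$ and $\alpha,\beta\ne0$, then $\delta_g(y_{\alpha,\beta})$ has nonzero components with first leg of degree $(\alpha,0)$ and of degree $(0,\beta)$. In that case $\alpha,\beta\in Q_J$. Therefore
$$y=m^-+y_0+m^+,$$
where $y_0\in L_J$, and $m^\pm\in N^\pm$ have all their degrees outside $Q_J$. At least one of $m^\pm$ is nonzero.

The second legs of $\delta_g(m^-)$, $\delta_g(y_0)$ and $\delta_g(m^+)$ have disjoint sets of degrees. So each of the three lies in $C'\otimes U$. By Proposition 3.2,
$$\delta_g(m^\pm)\in U_X^\pm\mathbb C[\Gamma]\otimes U .$$
As in that proposition, all degrees of $m^\pm$ are marked, so each of $m^\pm$ is homogeneous. By Lemma 2.2 each lies in some $M_k^\pm$ with $k\notin J$.

For a degree of $m^\pm$ we have $\alpha-\theta\beta\notin\mathbb RQ_J$. If $y_0$ were not a scalar, a degree of $y_0$ of maximal height would be marked, and it would have $\alpha-\theta\beta\in\mathbb RQ_J$. This contradicts Lemma 2.1(b). Thus $y_0\in\mathbb C$.

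By Proposition 3.2, $yg$ lies in neither $U^\geq$ nor $U^\leq$. So $0\ne m^-\in M_k^-$ and $0\ne m^+\in M_l^+$ for some $k,l\notin J$.

Since their degrees are marked, $K_kg$ and $K_lg$ lie in $\Gamma$. Hence $\alpha_k-\alpha_l\perp\Xi$. Lemma 2.1(b) gives $\theta\alpha_k\in-\alpha_l+\mathbb RQ_X$, so $K_k\notin\Gamma$.

*Step 2: new generators.* The space
$$Y=(M_k^-\oplus\mathbb C\oplus M_l^+)\cap BK_k$$
contains $y$ and is stable under $\operatorname{ad}U_X$ and $\operatorname{Ad}\Gamma$. By (5), its projections to the simple modules $M_k^-$ and $M_l^+$ are injective, hence bijective. So its highest weight line is spanned by an element $E_k^*+c_kZ_l+s_k$ with $c_k\ne0$. This gives $B_k\in B$.

The line is $\operatorname{Ad}\Gamma$-stable, so $\alpha_k+w_X\alpha_l\in\Xi$. This vector is orthogonal to $Q_X$, so it equals its image $\alpha_l+w_X\alpha_k$ under $w_X$. If $s_k\ne0$, then also $\alpha_k\in\Xi$. In that case $\alpha_k=-\theta\alpha_k=w_X\alpha_l$, so $l=k$ and $n_k=0$.

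Multiplying (3) on the right by $K_kK_l^{-1}\in\Gamma$ and rescaling gives $B_l\in B$, with $\tau l=k$. Thus $J\cup\{k,l\}$ is good, a contradiction. ∎

**Proposition 3.4.** *We have $B=B_{\mathbf d}$ for a datum $\mathbf d$ with lattice $\Xi$. If a datum $\mathbf d'$ has the same $J$ and $\Xi$, and $B_{\mathbf d'}\subset B$, then $\mathbf d'=\mathbf d$.*

*Proof.* Take a maximal good set $J$.

*Generation.* Filter $U$ by the number of factors $F_i$. Write $x\in B$ as $\sum_aF_ay_a$ plus lower terms. Here $y_a\in U^\geq$, and the $F_a$ are linearly independent monomials of one length $n$ in the $F_j$, $j\in J$.

Choose functionals $\varphi_a$ on $U^-$ dual to the $F_a$ and zero in other lengths. Extend them by $\varphi_a(uy)=\varphi_a(u)\varepsilon(y)$ for $y\in U^\geq$. Then
$$y_a=(\mathrm{id}\otimes\varphi_a)\Delta x\in B\cap U^\geq=U_X^+\mathbb C[\Gamma].$$
Let $B_a$ be the monomial in the $B_j$ corresponding to $F_a$. Subtracting $\sum B_ay_a$ from $x$ lowers $n$. By induction, $U_X$, $\Gamma$ and the $B_k$ generate $B$.

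*Conditions (D1)–(D3).* The isometry $-w_X\theta$ permutes the $\alpha_i$, $i\in J$, and this extends $\tau$ to $J$. Condition (D2) holds because $J$ is good.

Formula (3) and the uniqueness of $B_{\tau k}$ give the equations for $\bar c_kc_{\tau k}$ and $\bar s_k$. If $\tau k=k$, then $|c_k|^2>0$ forces $n_k$ to be even.

Suppose $l=\tau k$, $n_k=0$ and $\alpha_k\perp\alpha_l$. Then
$$(q_k-q_k^{-1})[B_k,B_l]=c_kK_lK_k^{-1}-c_lK_kK_l^{-1}+(c_l-c_k)K_k^{-1}K_l^{-1}.$$
Since $K_kK_l^{-1}\in\Gamma$ and $K_kK_l\notin\Gamma$, we get $c_k=c_l$.

*Condition (D4).* By uniqueness, $B_k$ is an $\operatorname{Ad}\Gamma$-eigenvector. So $s_k\ne0$ forces $\alpha_k\in\Xi$ and $k\in J_0$. It remains to show $s_k=0$ when $j,k\in J_0$ and $\langle\alpha_k,\alpha_j^\vee\rangle$ is odd.

Put $b=B_j$ and
$$N=S\big(\operatorname{ad}(U_{\{j\}})E_k+\operatorname{ad}(U_{\{j\}})E_k^*\big).$$
This is a finite-dimensional right $U_{\{j\}}$-module under $z\triangleleft u=S(u_{(1)})zu_{(2)}$. Its weights are odd, and it contains $B_k-s_kK_k^{-1}$. By (4),
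$$zb=b\,(z\triangleleft K_j^{-1})+z\triangleleft(b-s_jK_j^{-1})\qquad(z\in N).$$

Let $p(x,y)$ be the determinant of $y-xK_j^{-1}-b+s_jK_j^{-1}$ on $N$. Let $\mathsf L$ and $\mathsf R$ denote left and right multiplication by $b$ on $U$. The Cayley–Hamilton theorem over $\mathbb C[x]$ gives $p(\mathsf L,\mathsf R)N=0$. Hence
$$p(\mathsf L,\mathsf R)B_k=s_k\,p(\mathsf L,\mathsf R)K_k^{-1}\in B\cap U_{\{j\}}K_k^{-1}.$$
This intersection is a right coideal. It contains no group-like $K_j^mK_k^{-1}$, because $\theta=-1$ on $m\alpha_j-\alpha_k\ne0$. So it is zero.

Applying $\varepsilon$ gives $s_kp(s_j,s_j)=0$. By Lemma 2.4, applied to the dual of $N$, we have $p(s_j,s_j)\ne0$. Thus $s_k=0$.

*Uniqueness.* The pair $(J,\Xi)$ determines $X=\{j\in J:\alpha_j\perp\Xi\}$, and it determines $\tau$ through $-w_X\theta$. The parameters are then determined by (5). ∎

We call $\mathbf d$ *the datum of $B$*. Its set $J$ is the smallest one with $B\subset L_J$.

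## 4. Coideals of the function algebra

Let $A\subset\mathcal O$ be a left coideal $*$-subalgebra. For a module $V$ put
$$V^A=\{v:a_{f,v}\in A\text{ for all }f\in V^*\}.$$
By Peter–Weyl theory, $A=\bigoplus_\lambda V_\lambda^*\otimes V_\lambda^A$. Let $\Xi$ be generated by the weights of the nonzero weight components of vectors in the spaces $V^A$.

### 4.1 The stabilizer

The algebra $\mathcal O^*=\prod_\lambda\operatorname{End}V_\lambda$ acts on every module. Define
$$\mathcal B=(A^+\mathcal O)^\perp=\{x\in\mathcal O^*:x(v\otimes w)=v\otimes xw\text{ for all }v\in V^A\text{ and all }w\}.$$
This is a subalgebra, and it is stable under $x\mapsto x(\,\cdot\,a)$ for $a\in\mathcal O$. Consequently, tensoring on the right with a module preserves $\mathcal B$-submodules and $\mathcal B$-linear maps.

Let $\mathsf h$ be the Haar state. Let $\mathbb E:\mathcal O\to A$ be the orthogonal projection for the inner product $\mathsf h(ab^*)$. It preserves the Peter–Weyl blocks. It is right $A$-linear because $A^*=A$.

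The next lemma is well known. We include the proof.

**Lemma 4.1.** *The algebra $\mathcal B$ is $*$-invariant, and $V^{\mathcal B}=V^A$.*

*Proof.* We have $x^*(a)=\overline{x(S(a)^*)}$, and $a\mapsto S(a)^*=S^{-1}(a^*)$ is multiplicative. For $a\in A^+$,
$$S^{-1}(a)=-(a_{(2)}-\varepsilon(a_{(2)}))S^{-1}(a_{(1)})\in A^+\mathcal O.$$
So $A^+\mathcal O$ is stable under $a\mapsto S(a)^*$, which proves $\mathcal B^*=\mathcal B$.

Clearly $V^A\subset V^{\mathcal B}$. If $v\in V^{\mathcal B}$ and $a=a_{f,v}$, then $\Delta a-a\otimes1\in\mathcal O\otimes A^+\mathcal O$. The map $b\otimes b'\mapsto\mathbb E(bS(b'_{(1)}))b'_{(2)}$ kills $\mathcal O\otimes A^+\mathcal O$, by right $A$-linearity. It sends $\Delta a-a\otimes1$ to $a-\mathbb E(a)$. Hence $a\in A$. ∎

Put $B=B(A)=\mathcal B\cap U$. This is a right coideal $*$-subalgebra with $B\cap H=\Gamma_\Xi$, so Section 3 applies to it.

The annihilator $\mathfrak I$ of $A$ in $U$ is a left ideal and coideal, and $B=\{x:\Delta x-1\otimes x\in\mathfrak I\otimes U\}$. The same holds after restricting $A$ to $U^\leq$. By (F4),
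$$\mathfrak I=UB^+,\qquad \mathfrak I\cap U^\leq=U^\leq(B\cap U^\leq)^+.\tag{6}$$

We must show that nothing is lost in passing from $\mathcal B$ to $B$.

**Theorem 4.2.** *We have $A=\mathcal O^{B(A)}$.*

The proof occupies §§4.2–4.4.

### 4.2 Highest weight vectors

Let $J_1$ be the set of $i$ such that $F_i$ kills every weight-zero vector in every $V^A$.

**Lemma 4.3.** *For every dominant $\lambda$ we have $\mathcal B\xi_\lambda=L_{J_1}\xi_\lambda$.*

*Proof.* Put $W=\mathcal B\xi_\lambda$. For $v\in V^A$, compose $u\mapsto v\otimes u$ with the map (F2). This gives a $\mathcal B$-linear map $\Phi_v:V_\lambda\to V_\lambda\otimes V$. Since $\Phi_v\xi_\lambda=\xi_\lambda\otimes K_\lambda v$, we have $\Phi_vW\subset W\otimes V$.

Thus, for each $a\in A$, the space $W$ is stable under the operator
$$u\mapsto\sum_{\beta,r}a(K_{\mu+\beta}y_{\beta,r})\,x_{\beta,r}u\qquad(u\text{ of weight }\mu).\tag{7}$$

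*Step 1: $W$ is a sum of weight subspaces.* For $\nu\in P$, let $\chi_\nu$ be the character of $U^\leq$ with $\chi_\nu(F_i)=0$ and $\chi_\nu(h)=h(\nu)$. If $\nu\in\Xi$, then $\chi_\nu$ kills $\mathfrak I\cap U^\leq$, by Proposition 3.2 and (6). So on any finite-dimensional subspace of $U^\leq$ it agrees with some $a\in A$.

For a suitable such $a$, the operator (7) is $K_\nu$. Hence $W$ is stable under $\Gamma_\Xi$ and under all $K_\nu$ with $\nu\in\Xi$. Together these separate weights, because $\Xi\cap\Xi^\perp=0$.

*Step 2: $W$ is $L_{J_1}$-stable.* The orthogonal projection $e$ onto $W$ is $\mathcal B$-linear and preserves weights. As a vector of $V_\lambda\otimes V_\lambda^*$, it is the image of the coevaluation vector under $e\otimes1$. So it is $\mathcal B$-invariant and has weight zero.

By Lemma 4.1, $F_i$ kills this vector for $i\in J_1$. Since its weight is zero, so does $E_i$. Thus $e$ is $L_{J_1}$-linear.

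*Step 3: $E_kW=0$ for $k\notin J_1$.* Choose a unit vector $v\in V^A$ of weight zero with $F_kv\ne0$. The map $\Phi_v^*\Phi_v$ is $\mathcal B$-linear and preserves weights, so it fixes $\xi_\lambda$. Hence $\Phi_v$ is isometric on $W$.

For $u\in W$, decompose $\Phi_vu$ orthogonally by the weight of the second factor. The weight-zero term $u\otimes v$ already has norm $\|u\|$, so all other terms vanish. The term of weight $-\alpha_k$ is a nonzero multiple of $K_k^{-1}E_ku\otimes F_kv$. Therefore $E_ku=0$.

By Step 3, every $L_{J_1}$-highest weight vector of $W$ is a multiple of $\xi_\lambda$. So $W=L_{J_1}\xi_\lambda$. ∎

### 4.3 Reduction to $J_1=I$

We prove Theorem 4.2 by induction on $|I|$, simultaneously for all $G$. Suppose $J_1\ne I$, and put $L=L_{J_1}$.

If $\lambda$ has type $J_1$, then $W=\mathbb C\xi_\lambda$, and Step 2 above shows that $\omega_\lambda$ is $\mathcal B$-invariant. By (F3), $V^L\subset V^A$ for all $V$.

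An $L$-linear map $T:V\to V'$ is therefore a vector of $(V'\otimes V^*)^A$. As a map, it is the composite of $u\mapsto T\otimes u$ with the evaluation $V^*\otimes V\to\mathbb C$. So every $L$-linear map between modules is $\mathcal B$-linear.

Let $A_L$ be the restriction of $A$ to $L$. It is a coideal $*$-subalgebra for the Levi subgroup attached to $J_1$. By Peter–Weyl theory, $V^{A_L}$ is spanned by the images of the spaces $V'^A$ under $L$-linear maps $V'\to V$. Hence $V^{A_L}=V^A$.

By induction, $V^A=V^{B'}$ for a right coideal subalgebra $B'\subset L$ independent of $V$. The coideal property gives $B'\subset B(A)$. Thus $V^A\subset V^{B(A)}\subset V^{B'}=V^A$, as required.

### 4.4 The case $J_1=I$

Now $\mathcal B\xi_\lambda=V_\lambda$. An invariant vector orthogonal to $\xi_\lambda$ is orthogonal to $\mathcal B\xi_\lambda$, hence zero. So $\dim V_\lambda^A\le1$.

Put $\Lambda=\{\lambda:V_\lambda^A\ne0\}\subset\Xi$. For $\lambda\in\Lambda$, choose $v_\lambda\in V_\lambda^A$ with $\xi_\lambda^*(v_\lambda)=1$, and set $a_\lambda=a_{\xi_\lambda^*,v_\lambda}$. Projecting $V_\lambda\otimes V_\mu$ onto $V_{\lambda+\mu}$ shows that $\Lambda$ is a monoid and that $a_\lambda a_\mu=a_{\lambda+\mu}$.

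Let $r:A\to(U^\leq)^*$ be restriction. It is an algebra map with $r(a_\lambda)=\chi_\lambda$. Its kernel is stable under the left translations $a\mapsto a(y\,\cdot\,)$, $y\in U^\leq$. A nonzero kernel would therefore contain some $a_\lambda$. So $r$ is injective.

Let $\mathcal F_{\beta,\nu}$ be the space of functionals $yh\mapsto\varphi(y)h(\nu)$ on $U^\leq$, where $\varphi$ is supported on $U^-_{-\beta}$. Its elements have weight $\nu-\beta$ under left translation by $H$. The coproduct formula gives
$$(\chi_\lambda\psi)(yh)=h(\lambda)\psi(yh),\qquad \psi\chi_\lambda=q^{-(\beta,\lambda)}\chi_\lambda\psi\qquad(\psi\in\mathcal F_{\beta,\nu}).\tag{8}$$
Put
$$\widetilde A=\bigcup_{\lambda,\mu\in\Lambda}\chi_{-\lambda}\,r(A)\,\chi_{-\mu}\ \subset\bigoplus_{\beta\in Q_I,\ \nu\in\Xi}\mathcal F_{\beta,\nu}.$$
This space is stable under left translation by $H$. It is also stable under left and right multiplication by $\chi_\lambda$ for $\lambda\in\Lambda-\Lambda$.

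*Step 1: $\Xi=\Lambda-\Lambda$.* Let $\nu$ occur in $v\in V^A$. Choose $f$ supported on the $\nu$-weight space with $f(v)=1$. Then $r(a_{f,v})=\sum_\beta\psi_\beta$, with $\psi_\beta\in\mathcal F_{\beta,\nu+\beta}$ and $\psi_0=\chi_\nu$.

By (8), the part $\psi=\sum_{\beta\perp\Lambda}\psi_\beta$ that commutes with all $\chi_\lambda$, $\lambda\in\Lambda$, lies in $\widetilde A$. So $\chi_\lambda\psi=r(b)$ for some $\lambda\in\Lambda$ and some nonzero $b=\sum_{\mu\in\Lambda}a_{f_\mu,v_\mu}$ of left weight $\lambda+\nu$.

Let $y\in U^-_{-\beta}$ with $\beta\ne0$.

- If $\beta\perp\Lambda$, then $y\xi_\mu=0$ for all $\mu\in\Lambda$.
- Otherwise $r(b(y\,\cdot\,))=0$, because $\Lambda$ consists of dominant weights. Then $b(y\,\cdot\,)=0$.

In both cases $f_\mu(y\xi_\mu)=0$. Thus $f_\mu\in\mathbb C\xi_\mu^*$ for every $\mu$, and $\lambda+\nu\in\Lambda$.

*Step 2: $\widetilde A$ is graded.* For $\nu\in\Xi$, the weight $\nu-\beta$ and the functional $(\beta,\cdot)|_\Xi$ determine $(\beta,\nu)$, because $\Xi\cap\Xi^\perp=0$. By Step 1 and (8),
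$$\widetilde A=\bigoplus_{\beta\in Q_I,\ \nu\in\Xi}\chi_\nu R_\beta,\qquad R_\beta=\widetilde A\cap\mathcal F_{\beta,0}.$$

*Step 3: $E_kK_k^{-1}\in U^\leq+\mathfrak I$ for every $k$.* For $t\in\mathbb C$, the functional $\partial=E_kK_k^{-1}-t(K_k^{-1}-1)$ on $A$ satisfies
$$\partial(ab)=\partial(a)\,b(K_k^{-1})+\varepsilon(a)\,\partial(b).$$

We can choose $t$ so that $\partial(a_\lambda)=0$ for all $\lambda\in\Lambda$. If $(\alpha_k,\mu)\ne0$ for some $\mu\in\Lambda$, choose $t$ with $\partial(a_\mu)=0$ and apply $\partial$ to $a_\lambda a_\mu=a_\mu a_\lambda$. Otherwise $\alpha_k\perp\Xi$. Then $\lambda-\alpha_k\notin\Xi$ does not occur in $v_\lambda$, and $t=0$ works.

Now $\partial(a_\lambda ba_\mu)=q^{-(\alpha_k,\mu)}\partial(b)$. Since $r$ is injective, $\partial$ extends to a functional on $\widetilde A$ with
$$\partial(\chi_\nu\psi\chi_{\nu'})=q^{-(\alpha_k,\nu')}\partial(\psi)\qquad(\nu,\nu'\in\Xi).$$

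Suppose $\partial(R_\beta)\ne0$. Then (8) gives $\beta-\alpha_k\perp\Xi$. Moreover, $\partial$ vanishes on left weights outside $\Xi\cup(\alpha_k+\Xi)$, so $-\beta$ lies in one of these two cosets. These conditions leave at most two values of $\beta$.

For each of them, represent $\partial|_{R_\beta}$ by an element of $U^-_{-\beta}$. Let $u$ be the sum of these elements. By Step 2 and (8), $\partial$ and $u$ agree on $A$. So $\partial-u\in\mathfrak I$.

*Step 4: the datum of $B$ has $J=I$.* Suppose $k\notin J$, and take $\lambda$ of type $J$. By (6), $\mathfrak I$ kills the $L_J$-invariant vector $\omega_\lambda$. Step 3 then gives $E_k\omega_\lambda\in U^\leq\omega_\lambda$. This is impossible, since $E_k\omega_\lambda$ is nonzero of weight $\alpha_k$.

*Step 5: conclusion.* We now have $B_i\in F_i+U^\geq$ in $B$ for every $i\in I$. Induction on height gives $B\xi_\lambda=V_\lambda$. As before, $\xi_\lambda^*$ is injective on $V_\lambda^B$.

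Let $v\in V_\lambda^B$ with $\xi_\lambda^*(v)=1$, and put $a=a_{\xi_\lambda^*,v}$. Invariance under $\Gamma_\Xi$ gives $\lambda\in\Xi$. By Step 1 there is $\mu\in\Lambda$ with $\lambda+\mu\in\Lambda$.

The image of $v\otimes v_\mu$ in $V_{\lambda+\mu}$ is $B$-invariant with top coefficient $1$. So it equals $v_{\lambda+\mu}$, and $aa_\mu=a_{\lambda+\mu}$. Therefore
$$\mathbb E(a)\,a_\mu=a_{\lambda+\mu}\ne0.$$
Thus $A$ meets the Peter–Weyl block of $V_\lambda$ nontrivially, and $V_\lambda^A=V_\lambda^B$. This proves Theorem 4.2. ∎

## 5. Proof of Theorems A and B

**Surjectivity.** For Theorem B this is Proposition 3.4.

For Theorem A, Theorem 4.2 gives $A=\mathcal O^{B_{\mathbf d}}$, where $\mathbf d$ is the datum of $B(A)$. For $j\in J_0$, the element $B_j-s_j$ kills each $V^A$. By Lemma 2.4, all weights occurring in $V^A$ are even on $\alpha_j^\vee$. Hence $\mathbf d$ is even.

**Existence of invariants.** It remains to show that no datum degenerates. For this we use Letzter's quantum Cartan–Helgason theorem.

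> **Theorem** ([L2, Theorem 3.4]). Let $q$ be an indeterminate, and let $(J,X,\tau)$ satisfy (D1). Let the $c_k$ be nonzero, with $c_k=c_{\tau k}$ whenever $n_k=0$ and $\alpha_k\perp\alpha_{\tau k}$. Let $s_k=0$ unless $k\in J_0$ and $\langle\alpha_k,\alpha_j^\vee\rangle$ is even for all $j\in J_0$.
>
> Let $\lambda$ be a $J$-dominant integral weight that is orthogonal to $Q_X$ and to all $\alpha_k-\alpha_{\tau k}$, and is even on $\alpha_j^\vee$ for $j\in J_0$. Then the simple $U_J$-module of highest weight $\lambda$ has a nonzero functional invariant under $U_X$, the $K_kK_{\tau k}^{-1}$ and the $B_k$.

Letzter states this for left coideal subalgebras and invariant vectors. One passes between the two forms by applying $S^{-1}$ and dualizing. The conditions on $\lambda$ are the classical Cartan–Helgason conditions, written in terms of the Satake diagram.

In an integral form of the module, the existence of such a functional is the vanishing of certain minors. It therefore persists when $q$ is specialized to a number in $(0,1)$. We apply this to each $\tau$-orbit of components of $J$ and take the tensor product.

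Let $\mathbf d$ be even, and let $\lambda\in\Xi$ be $J$-dominant. Since $B'_{\mathbf d}$ is $*$-invariant, we obtain a nonzero $B'_{\mathbf d}$-invariant vector $v$ in the simple $L_J$-module of highest weight $\lambda$. The highest weight vector is cyclic for $B'_{\mathbf d}$. So $v$ is unique up to a scalar and has nonzero top component.

The group $\Gamma_\Xi$ normalizes $(B'_{\mathbf d})^+$, by (D2) and (D4). Hence $\gamma v=\gamma(\lambda)v=v$ for $\gamma\in\Gamma_\Xi$, and $v$ is $B_{\mathbf d}$-invariant. This $L_J$-module embeds in the simple $U$-module with extremal weight $\lambda$.

**Injectivity in Theorem A.** Put $A=\mathcal O^{B_{\mathbf d}}$, a left coideal $*$-subalgebra. Let $\mathbf d'$ be the datum of $B(A)\supset B_{\mathbf d}$, with set $J'$ and lattice $\Xi'$. Then $\Xi'\subset\Xi$, and $\Xi'$ contains all $J$-dominant elements of $\Xi$.

Let $\sigma$ be the sum of the positive roots of $J$. Then $\sigma-\theta\sigma$ lies in $\Xi$ and pairs positively with every $\alpha_k$, $k\in J\setminus X$. So the $J$-dominant elements generate $\Xi$, and $\Xi'=\Xi$.

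Clearly $J\subset J'$. If $\lambda$ has type $J$, then $\omega_\lambda$ is invariant under $B_{\mathbf d}$, hence under $B(A)$. For $k\notin J$, no element of $F_k+U^\geq$ acts on $\omega_\lambda$ by a scalar. Thus $J'=J$.

Proposition 3.4 now gives $\mathbf d'=\mathbf d$. So $A$ determines $\mathbf d$, which proves Theorem A. We have also shown that $B_{\mathbf d}\cap H=\Gamma_\Xi$ for even data.

**Completion of Theorem B.** Let $\mathbf d$ be any datum. Let $\Xi_0\subset\Xi$ be the finite-index subgroup of weights that are even on $\alpha_j^\vee$ for all $j\in J_0$. For $j\in J_0$ we have
$$\langle\alpha_k-\theta\alpha_k,\alpha_j^\vee\rangle=2\langle\alpha_k,\alpha_j^\vee\rangle .$$
Together with (D4), this shows that replacing $\Xi$ by $\Xi_0$ gives an even datum. So $B_{\mathbf d}\cap H\subset\Gamma_{\Xi_0}$.

Every group-like in $B_{\mathbf d}$ has the form $\gamma K_\beta$, with $\gamma\in\Gamma_\Xi$ and $\beta$ in the root lattice. Then $\beta\perp\Xi_0$, and so $\beta\perp\Xi$. Thus $B_{\mathbf d}\cap H=\Gamma_\Xi$. The algebra $B_{\mathbf d}$ therefore determines $\Xi$ and $J$, and by Proposition 3.4 it determines $\mathbf d$. ∎

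## 6. Proof of Corollary C

Let $\phi$ be an idempotent state. The map $(\mathrm{id}\otimes\phi)\Delta$ is a conditional expectation of $\mathcal O$ onto a left coideal $*$-subalgebra $A$, and $\phi\circ S=\phi$; see [FST, §3]. On each unitary module, $\phi$ acts as a contractive idempotent with image $V^A$. It is thus the orthogonal projection onto $V^A$, so $A$ determines $\phi$.

Let $2\rho$ be the sum of the positive roots. Since $S^2=\operatorname{Ad}K_{-2\rho}$ on $U$, the functional $\phi$ commutes with $K_{2\rho}$. Hence $B(A)=B_{\mathbf d}$ is $\operatorname{Ad}K_{2\rho}$-stable.

If $k\in J\setminus X$, decomposing $B_k$ into eigenvectors gives $F_k\in B(A)$. This contradicts the definition of $X$. Thus $J=X$, and $B(A)=U_X\mathbb C[\Gamma_\Xi]$ is a Hopf $*$-subalgebra.

Restricting $\mathcal O$ to this Hopf $*$-subalgebra defines a closed quantum subgroup of $G_q$. Its Haar state is an idempotent state with the same algebra $A$, so it equals $\phi$.

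Conversely, every pair $(X,\Xi)$ as in the statement is an even datum with $J=X$ and gives such a state. Distinct pairs give distinct states by Theorem A. ∎
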